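\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title{Picard modular groups and Property (FA)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Frohman and Fine, all Bianchi groups but one split as amalgams. In 2007 Stover asked whether their complex hyperbolic counterparts, the Picard modular groups $SU(2,1;\cO_d)$, have Serre's property (FA). We show that in general they do not: for every $d\equiv3\pmod 8$ with $d>3$, and every even $n$, the group $SU(n,1;\cO_d)$ maps onto the infinite dihedral group. We then show that changing the Hermitian lattice at the ramified primes reverses the answer. If a prime $p\geq11$ divides $d$, then the resulting lattice in $SU(n,1)$ has (FA), and so do all of its congruence subgroups of level prime to $p$. This gives towers of cusped complex hyperbolic manifolds, in every dimension $n\geq2$, whose fundamental groups have (FA).
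\end{abstract}

\section{Introduction}

In \cite{Ser80}, Serre introduced property (FA), which requires every action of a group on a tree to have a fixed point. It follows from Kazhdan's property (T), so among lattices in simple Lie groups it is in question only for $SO(n,1)$ and $SU(n,1)$. Let $d$ be a squarefree positive integer, and $\cO_d$ the ring of integers of $\Q(\sqrt{-d})$. For the Bianchi groups $PSL_2(\cO_d)$ the picture is complete: (FA) holds for $d=3$ \cite{Ser80}, and fails for all other $d$ \cite{FF88}. Their analogues in complex hyperbolic geometry are the \emph{Picard modular groups}
\[
\Gamma_d=SU(n,1;\cO_d)=SU(L_d),\qquad n\geq2,
\]
where $L_d$ is $\cO_d^{n+1}$ with the Hermitian form $-|x_0|^2+|x_1|^2+\dots+|x_n|^2$.\footnote{For $n=2$ one often uses the antidiagonal form, which is equivalent to this one over $\Z$.} Stover \cite{Sto07} proved that $PU(2,1;\cO_3)$ has (FA), and asked whether $SU(2,1;\cO_d)$ or $PU(2,1;\cO_d)$ has it for $d\neq3$. He also found towers of lattices with (FA) in $SU(2,1)$. These are cocompact, come from division algebras, and rely on the work of Rogawski \cite{Rog90}. The Picard modular groups are of a different nature, as they have congruence subgroups with infinite abelianization \cite{Kaz77,Shi79}.

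In this paper we show that both behaviors occur among the stabilizers of Hermitian $\cO_d$-lattices. Our first result gives a negative answer to Stover's question, for a set of $d$ of positive density.

\begin{thm}\label{thm:main}
Let $n\geq2$ be even, and let $d\equiv3\pmod8$, $d>3$. Then $SU(n,1;\cO_d)\cong PU(n,1;\cO_d)$ maps onto $\Z/2\Z*\Z/2\Z$. In particular, it is a nontrivial amalgam and does not have (FA).
\end{thm}

Next, let $L'_d$ be $\cO_d^{n+1}$ with the Gram matrix $\mathbb H\oplus I_{n-1}$, where
\begin{equation}\label{eq:H}
\mathbb H=\begin{pmatrix}0&\delta\\-\delta&0\end{pmatrix},\qquad\delta=\sqrt{-d}.
\end{equation}
Borrowing a name which is in use for small $d$ (see \cite{You26}), we call $\Gamma'_d=SU(L'_d)$ the \emph{sister} of $\Gamma_d$. The two lattices span isometric Hermitian spaces, so the two groups are commensurable. We denote by $\Gamma'_d(N)$ the principal congruence subgroup of level $N$.

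\begin{thm}\label{thm:main2}
Let $n\geq2$, let $p\geq11$ be a prime which divides $d$, and let $N$ be prime to $p$. Then every lattice in $SU(n,1)$ which contains $\Gamma'_d(N)$ has (FA). In particular, $\Gamma'_d$ has (FA) whenever $d\nmid210$.
\end{thm}

Both theorems are proved in \S\ref{sec:final}, where we also list the cases which remain open. The groups $\Gamma'_d(3^k)$, $k\geq1$, are torsion-free and have trivial intersection, so we obtain towers of cusped manifolds with (FA). As far as we know, no torsion-free non-uniform lattice in $SU(n,1)$ was previously shown to have this property.

Theorem \ref{thm:main} comes from a one-form which is invariant up to sign. We construct it in \S\ref{sec:theta} from the gradient of an odd theta function.

\begin{thm}\label{thm:form}
For $n$ and $d$ as in Theorem \ref{thm:main}, there exist a nonconstant holomorphic function $f$ on the ball $\B^n$ and a surjective character $\chi\colon\Gamma_d\to\{\pm1\}$, such that $g^*df=\chi(g)\,df$ for all $g\in\Gamma_d$.
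\end{thm}

Theta series have been used to produce one-forms on ball quotients since \cite{Kaz77,Shi79}, and the point here is the exact control of the level. The closest earlier work is that of Dimitrov and Ramakrishnan \cite{DR15,DR25}. Using Rogawski's classification and the root numbers of canonical Hecke characters, they found one-forms on Picard modular surfaces with $d\equiv3\pmod8$, at a level predicted by Gross, which has index two at each ramified prime. The case $n=2$ of Theorem \ref{thm:form} can be extracted from their results, although its consequence for (FA) seems not to have been noticed. Our construction is explicit, uses no representation theory, and works in all even dimensions.

For Theorem \ref{thm:main2} it is not enough to rule out one-forms, since a tree need not be a line. By the work of Gromov and Schoen \cite{GS92}, an action on a tree without a fixed point gives a quadratic differential which is locally the square of a closed one-form. We call such a differential \emph{closed} (cf.\ \cite{BdO13}). The main ingredient is then the following theorem, which occupies \S\ref{sec:vanishing}.

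\begin{thm}\label{thm:vanishing}
Let $L$ be an integral Hermitian $\cO_d$-lattice of signature $(n,1)$, $n\geq2$. Let $p\geq11$ be a prime which divides $d$, and assume that $L\otimes\Z_p$ has an orthogonal summand with Gram matrix $\mathbb H\oplus(1)$. If $N\geq3$ is prime to $p$, then there is no nonzero closed quadratic differential on $SU(L)(N)\backslash\B^n$.
\end{thm}

Vanishing theorems for symmetric differentials were used by Klingler \cite{Kli13} to prove rigidity results for lattices coming from division algebras. His proofs are automorphic, whereas ours takes place in characteristic $p$.

Let us sketch it for $n=2$. Although $p$ is ramified, our surface has a smooth model at $p$, by a theorem of Pappas and Rapoport \cite{PR09}. Its reduction contains a configuration of rational curves with conormal bundles of degree $3p-1$. Each curve has $p+1$ special points, and $p+1$ branches pass through each such point. A quadratic differential pulls back to zero on a rational curve. If it is closed, this forces it to vanish to order at least $p-2$ at each special point. Counting zeros along one curve gives the last step in the chain
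\begin{align*}
\text{no (FA)}&\ \Longrightarrow\ \text{a closed differential over }\C\\
&\ \Longrightarrow\ \text{a closed differential over }\overline{\F}_p\ \Longrightarrow\ p\leq7.
\end{align*}

\section{Preliminaries}

In this section we recall what we need about actions on trees and about ball quotients.

\subsection{Property (FA)}\label{subsec:FA}

Trees are simplicial, but not necessarily locally finite, and we identify them with their geometric realizations. A group has \emph{property (FA)} if each of its actions on a tree fixes a point. We use the following facts from \cite[\S I.6]{Ser80}.
\begin{enumerate}
\item A group which maps onto a nontrivial amalgam is itself such an amalgam, and does not have (FA).
\item If a subgroup of finite index has (FA), then so does the whole group.
\item If a finitely generated group fixes an end of a tree but no point, then it maps onto $\Z$.
\item A finitely generated nilpotent group acting on a tree either fixes a point, or acts by translations on an invariant line.
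\end{enumerate}

\subsection{Ball quotients}\label{subsec:ball}

Write $E=\Q(\delta)\subset\C$ and $\cO=\cO_d$. Hermitian forms $\langle\,,\rangle$ are linear in the first variable. For a Hermitian $\cO$-lattice $L$ of signature $(n,1)$, $n\geq2$, the group $SU(L)$ is a non-uniform lattice in $SU(n,1)$. For $N\geq3$ its principal congruence subgroup $\Gamma=SU(L)(N)$ is neat. Thus $X=\Gamma\backslash\B^n$ is a manifold, and its cusp groups are lattices in the Heisenberg group. The variety $X$ has a normal projective compactification with finite boundary \cite{BB66}. Since this boundary has codimension at least two, we have the \emph{Koecher principle} (see \cite{Ser66}): holomorphic functions on $X$ are constant, and holomorphic sections of algebraic vector bundles on $X$ are algebraic.

Choose coordinates $x=(x_0,x')\in\C\times\C^n$ on $L\otimes\R$ in which the form is $-|x_0|^2+|x'|^2$. A point $t\in\B^n\subset\C^n$ corresponds to the negative line through $v_t=(1,t)$. This line is the kernel of $q_t(x)=x'-x_0t$, so for $g\in SU(n,1)$ we can define a scalar $j=j(g,t)$ and an $n\times n$ matrix $J=J(g,t)$ by
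\[
gv_t=j\,v_{gt},\qquad q_{gt}(gx)=J\,q_t(x).
\]
Then $j\det J=1$. Differentiating the first equation and applying $q_{gt}$ gives
\begin{equation}\label{eq:jac}
d(gt)=j^{-1}J\,dt.
\end{equation}
Consider also the $\R$-linear isomorphism
\[
P_t\colon L\otimes\R\to\C^{n+1},\qquad P_t(x)=\big(-\langle v_t,x\rangle,\ q_t(x)\big).
\]
It depends holomorphically on $t$, and satisfies
\begin{equation}\label{eq:P}
P_{gt}(gx)=D\,P_t(x),\qquad D=\diag(j^{-1},J),\qquad\det D=j^{-2}.
\end{equation}
The tori $\C^{n+1}/P_t(L)$ form the universal abelian variety $\mathcal A$ over $X$. For $n=2$ the Jacobian in \eqref{eq:jac} has determinant $j^{-3}$, and comparing with \eqref{eq:P} we obtain
\begin{equation}\label{eq:KS}
(\det TX)^{\otimes2}\cong(\det\Lie\mathcal A)^{\otimes3}.
\end{equation}
This isomorphism is algebraic, by the Koecher principle.

\section{One-forms from theta functions}\label{sec:theta}

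In this section we prove Theorem \ref{thm:form}. We fix an even $n\geq2$ and $d\equiv3\pmod8$ with $d>3$, and denote $m=n+1$, $L=L_d$ and $\eta=(1+\delta)/2$.

\subsection{The odd theta function}

For $z\in\C^m$ and $\tau$ in the Siegel upper half space, let
\[
\vartheta(z,\tau)=\sum_{k\in(\Z+\frac12)^m}\exp\Big(\pi i\,k^{\top}\tau k+2\pi i\,k^{\top}z+\pi i\sum\nolimits_rk_r\Big).
\]
Since $m$ is odd, $\vartheta$ is odd in $z$. We recall its transformation law. A symplectic basis $\beta=(a_r,b_r)$ of a principally polarized lattice in $\C^m$ gives matrices $\Omega_a,\Omega_b$, with columns $a_r$ and $b_r$, such that $\Omega_b^{-1}\Omega_a$ lies in the Siegel space. It also gives a quadratic form modulo $2$, and a function defined up to sign:
\begin{align*}
Q_\beta\Big(\sum x_ra_r+y_rb_r\Big)&=\sum(x_ry_r+x_r+y_r),\\
\vartheta_\beta(z)&=\det(\Omega_b)^{-1/2}\,\vartheta(\Omega_b^{-1}z,\Omega_b^{-1}\Omega_a).
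\end{align*}
Denote by $\mathcal G\leq Sp_{2m}(\Z)$ the group of changes of basis which preserve $Q_\beta$.

\begin{thm}[{\cite[\S V.1]{Igu72}, \cite[\S8.6]{BL04}}]\label{thm:transf}
If $\beta'$ is obtained from $\beta$ by $\gamma\in\mathcal G$, then $\vartheta_{\beta'}(z)=\kappa\,e^{q(z)}\vartheta_\beta(z)$, where $q$ is a quadratic form and $\kappa^8=1$. The number $\kappa^2$ depends only on $\gamma$, and equals $1$ if $\gamma\equiv I\pmod4$.
\end{thm}

Composing changes of basis shows that $\kappa^2$ is a character of $\mathcal G$.

Our lattice $L$ carries the alternating form $(\langle x,y\rangle-\langle y,x\rangle)/\delta$, with symplectic basis
\[
a_0=\bar\eta e_0,\qquad a_r=\eta e_r\ \ (1\leq r\leq n),\qquad b_r=e_r\ \ (0\leq r\leq n).
\]
The norm of $x\eta+y$ is $\frac{d+1}4x^2+xy+y^2$, and $\frac{d+1}4$ is odd. Hence the quadratic form of this basis is $\langle x,x\rangle\bmod2$, and so $\Gamma_d\leq\mathcal G$. This is where the assumption $d\equiv3\pmod8$ is used.

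\begin{lem}\label{lem:kappa}
The character $\kappa^2$ is trivial on $\Gamma_d$.
\end{lem}

\begin{proof}
As $Sp_{2m}(\Z)\to Sp_{2m}(\Z/4\Z)$ is onto, the image of $\mathcal G$ modulo $4$ contains the unitary group $H$ of $L/4L$. Thus $\kappa^2$ defines a character of $H$ of order dividing $4$. It is trivial on the subgroup $H_0$ generated by the commutators and the elements of order three, so it suffices to show that $H_0$ contains all elements of determinant one.

The prime $2$ is inert in $E$. Therefore $L/4L$ has an orthonormal basis, and the elements of norm one in $\cO/4\cO$ form a group $\{\pm1\}\times\langle\zeta\rangle$, with $\zeta$ of order three. For $m\geq3$ the unitary group of $\F_4^m$ is generated by its reflections of order three \cite[\S II.3]{Die71}. These lift to reflections of order three in $H$, so $H=H_0H_1$, where
\[
H_1=\{I+2Y\mid Y\in M_m(\F_4)\text{ is Hermitian}\}.
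\]
Commutators of $H_1$ with the matrices $\diag(1,\dots,\zeta,\dots,1)$ generate all $Y$ with zero diagonal. Commutators with permutation matrices give all diagonal $Y$ of trace zero. Hence $[H:H_0]\leq2$. The character $\det^3$ is trivial on $H_0$ but not on $\diag(-1,1,\dots,1)$, so its kernel is exactly $H_0$.
\end{proof}

\subsection{The one-form}

For $t\in\B^n$ denote
\[
T=\begin{pmatrix}0&t^{\top}\\t&0\end{pmatrix},\qquad R=(I-T)^{-1},\qquad c=\frac{\pi}{\sqrt d}.
\]
The basis $(P_ta_r,P_tb_r)$ of $P_t(L)$ has $\Omega_b=I-T$ and $\Omega_a=\eta I-\bar\eta T$, so its period matrix is $\tau(t)=\bar\eta I+\delta R$. This matrix is symmetric, and its imaginary part $\frac{\sqrt d}2R(I-TT^*)R^*$ is positive definite. We define
\[
\Theta(t,z)=\det(R)^{1/2}\,e^{c\,z^{\top}Rz}\,\vartheta(Rz,\tau(t)),\qquad
\omega=\sum_{r=1}^n\frac{\partial\Theta}{\partial z_r}(t,0)\,dt_r,
\]
where $z=(z_0,\dots,z_n)$ and the square root equals $1$ at $t=0$.

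\begin{prop}\label{prop:omega}
The form $\omega$ is closed, and $g^*\omega=\pm\omega$ for every $g\in\Gamma_d$.
\end{prop}

\begin{proof}
Let $G(t)$ be the differential of $\Theta(t,\cdot)$ at $z=0$. Since $\vartheta$ vanishes at the origin, factors of the form $e^{q(z)}$ do not affect it. By \eqref{eq:P}, the basis $(P_{gt}a_r,P_{gt}b_r)$ is the image under $D$ of the basis $(P_tg^{-1}a_r,P_tg^{-1}b_r)$ of $P_t(L)$. Theorem \ref{thm:transf} and Lemma \ref{lem:kappa} now give
\[
G(gt)\circ D=\pm\det(D)^{-1/2}G(t)=\pm j\,G(t),
\]
and the sign does not depend on $t$, by continuity. Restricting to the last $n$ coordinates and using \eqref{eq:jac}, we obtain $g^*\omega=\pm\omega$.

Completing the square in each term of $\vartheta$ gives
\[
\Theta(t,z)=\sum_kc_k\,\gamma_t(z+\delta k),\qquad\gamma_t(u)=\det(R)^{1/2}e^{c\,u^{\top}Ru},
\]
with constants $c_k$ which do not depend on $t$ or $z$. One computes
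\[
\frac{\partial\gamma_t}{\partial t_r}=\big(R_{0r}+2c\,(Ru)_0(Ru)_r\big)\gamma_t=\frac1{2c}\,\frac{\partial^2\gamma_t}{\partial u_0\,\partial u_r},
\]
so that $\Theta$ satisfies the heat equation
\begin{equation}\label{eq:heat}
2c\,\partial_{t_r}\Theta=\partial_{z_0}\partial_{z_r}\Theta\qquad(1\leq r\leq n).
\end{equation}
Thus $\partial_{t_s}\partial_{z_r}\Theta$ is symmetric in $r$ and $s$, which means that $d\omega=0$.
\end{proof}

\subsection{Non-vanishing}

Let $f$ be the primitive of $\omega$ with $f(0)=0$. We have $\Theta(0,z)=\prod_{r=0}^n\sigma(z_r)$, where $\sigma(z)=e^{cz^2}\vartheta(z,\eta)$ is formed with the theta function in one variable. By \eqref{eq:heat}, for every multi-index $\alpha\neq0$,
\begin{equation}\label{eq:taylor}
\partial^\alpha f(0)=(2c)^{1-|\alpha|}\,\sigma^{(|\alpha|-1)}(0)\prod_{r=1}^n\sigma^{(\alpha_r)}(0).
\end{equation}
Write $\sigma=\sum\sigma_sz^s$ and $\Sigma=\{s\mid\sigma_s\neq0\}$. The function $\sigma$ is odd, with simple zeros at the points of $\cO$. Hence $\Sigma$ is an infinite set of odd numbers which contains $1$. For $n=2$ this already gives $\partial_{t_1}\partial_{t_2}f(0)\neq0$. In general we need to bound the gaps in $\Sigma$.

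\begin{lem}\label{lem:gaps}
We have $3\in\Sigma$. If $3\leq s<s'$ are consecutive elements of $\Sigma$, then $s'\leq2s+3$.
\end{lem}

\begin{proof}
With $q=e^{2\pi i\eta}=-e^{-\pi\sqrt d}$, Jacobi's product formula gives
\[
\frac{\sigma_3}{\sigma_1}=\frac{\pi}{\sqrt d}-\frac{\pi^2}6+4\pi^2\sum_{k\geq1}\frac{q^k}{(1-q^k)^2}.
\]
Since $d\geq11$, this is less than $0.95-1.64+0.01<0$.

The function $u=(\log\sigma)''$ differs from $-\wp$ by a constant, so that $u''+6u^2+c_1u+c_2=0$ for some constants $c_1,c_2$. Multiplying by $\sigma^2$, we obtain
\[
\mathcal E(\sigma):=\sigma\sigma''''-4\sigma'\sigma'''+3(\sigma'')^2+c_1\big(\sigma\sigma''-(\sigma')^2\big)+c_2\sigma^2=0.
\]
Let $\sigma_{\leq s}$ be the Taylor polynomial of $\sigma$ of degree $s$. Then
\[
0=\mathcal E(\sigma)=\mathcal E(\sigma_{\leq s})+\sigma_1\sigma_{s'}\,s'(s'-1)(s'-2)(s'-7)\,z^{s'-3}+O(z^{s'-2}),
\]
and $\mathcal E(\sigma_{\leq s})$ is a polynomial of degree at most $2s$. If $s'>2s+3\geq9$, then the coefficient of $z^{s'-3}$ on the right is nonzero, a contradiction.
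\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:form}]
Let $s'$ be the smallest element of $\Sigma$ with $s'\geq n-1$. By Lemma \ref{lem:gaps}, $s'=n-1$ if $n\leq4$, and otherwise $s'\leq2(n-3)+3$. Thus $s'+1$ is an even number between $n$ and $3n$, and we can write $s'+1=\alpha_1+\dots+\alpha_n$ with $\alpha_r\in\{1,3\}$. By \eqref{eq:taylor} we have $\partial^\alpha f(0)\neq0$. Hence $\omega\neq0$, and the signs in Proposition \ref{prop:omega} form a character $\chi$.

Formula \eqref{eq:taylor} also shows that $f$ is odd in each variable. The element $\diag(-1,-1,1,\dots,1)$ of $\Gamma_d$ acts by $t\mapsto(t_1,-t_2,\dots,-t_n)$, so $\chi$ takes on it the value $(-1)^{n-1}=-1$.
\end{proof}

\section{Harmonic maps}\label{sec:harmonic}

In this section we pass from actions on trees to holomorphic differentials. We let $\Gamma=SU(L)(N)$ and $X=\Gamma\backslash\B^n$ be as in \S\ref{subsec:ball}, with $n\geq2$ and $N\geq3$.

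\begin{defn}
A \emph{quadratic differential} on $X$ is a holomorphic section $\varphi$ of $\Sym^2\Omega^1_X$. It is \emph{closed} if on some nonempty open set (in the analytic topology) it is the square of a closed holomorphic one-form.
\end{defn}

Suppose that $n=2$, and write $\varphi=\varphi_{11}dx^2+2\varphi_{12}\,dx\,dy+\varphi_{22}dy^2$ in local coordinates. If $\varphi=(a\,dx+b\,dy)^2$ with $\partial_ya=\partial_xb$, then
\begin{equation}\label{eq:closed}
\varphi_{12}^2=\varphi_{11}\varphi_{22},\qquad\varphi_{12}\,\partial_y\varphi_{11}=\varphi_{11}\,\partial_x\varphi_{22}.
\end{equation}
By analytic continuation, a closed differential satisfies \eqref{eq:closed} in every system of \'etale coordinates on a Zariski open subset of $X$. These equations make sense in positive characteristic as well.

\begin{thm}[\cite{GS92,KS97,Sun03}]\label{thm:GS}
Let $\Gamma$ act on a tree $\mathcal T$. Assume that it fixes no end, or that $\mathcal T$ is a line on which it acts by translations. If there is an equivariant map $\B^n\to\mathcal T$ of finite energy over $X$, then there is an equivariant harmonic map $u$ of finite energy. This map is locally Lipschitz. Off a closed set of Hausdorff codimension at least two, it is locally a pluriharmonic function with values in a segment of $\mathcal T$.
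\end{thm}

Existence is proved in \cite[\S2]{KS97}, and for a line it is $L^2$ Hodge theory. Regularity and pluriharmonicity, for maps of finite energy on complete K\"ahler manifolds, are \cite[Thms.\ 6.4, 7.2, 7.3]{GS92}. There the tree is assumed to be locally finite, but this is needed only for the local regularity theory, which holds for all trees by \cite{Sun03}.

\begin{prop}\label{prop:tree}
If $\Gamma$ does not have (FA), then $X$ carries a nonzero closed quadratic differential.
\end{prop}

\begin{proof}
Let $\Gamma$ act on $\mathcal T$ without a fixed point. If it fixes an end then it maps onto $\Z$, and we replace $\mathcal T$ by a line. To apply Theorem \ref{thm:GS} we need a map of finite energy.

Let $\Delta$ be a cusp group, which is a lattice in the Heisenberg group $\mathcal U$. Identify a corresponding horoball with $\mathcal U\times[0,\infty)$. With holomorphic curvature $-4$, the horizontal directions at height $s$ are scaled by $e^{-s}$ and the central one by $e^{-2s}$, so the volume element is scaled by $e^{-2ns}$. If $\Delta$ fixes a point of $\mathcal T$, we map the horoball to this point. Otherwise $\Delta$ translates a line in $\mathcal T$, through a homomorphism $\Delta\to\R$. This extends to a homomorphism $\ell\colon\mathcal U\to\R$, which is trivial on the center, and we map the horoball to this line by $(h,s)\mapsto\ell(h)$. The energy density is $O(e^{2s})$, which is integrable over the cusp since $n\geq2$. The rest of $X$ is compact and $\mathcal T$ is contractible, so these maps extend to an equivariant locally Lipschitz map of finite energy.

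Let $u$ be the resulting harmonic map. It is not constant, as there is no fixed point. On the regular set, $\partial u$ is a closed holomorphic one-form, defined locally up to sign. Hence $\varphi=(\partial u)^2$ is well defined there, $\Gamma$-invariant and nonzero. Being locally bounded, it extends holomorphically across the singular set \cite{Shf68}.
\end{proof}

\section{Vanishing theorems}\label{sec:vanishing}

In this section we prove Theorem \ref{thm:vanishing}. We denote $k=\overline{\F}_p$, and begin by describing the geometry which rules out closed differentials.

\begin{defn}\label{def:net}
Let $S$ be a smooth surface over $k$. A \emph{net} on $S$ is a nonempty set $\mathcal Z$ of unramified morphisms $\nu\colon\PP^1\to S$, each of which satisfies:
\begin{enumerate}
\item $\deg\nu^*\Omega^1_S=3(p-1)$.
\item There are $p+1$ \emph{marked points} $w\in\PP^1$, such that through each $\nu(w)$ pass $p+1$ branches of members of $\mathcal Z$ with pairwise distinct tangent lines.
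\end{enumerate}
\end{defn}

\begin{prop}\label{prop:net}
Let $p\geq11$, and let $S$ be a smooth connected surface over $k$, not necessarily proper, which carries a net. If $\varphi\in H^0(S,\Sym^2\Omega^1_S)$ satisfies \eqref{eq:closed} in all local coordinates, then $\varphi=0$.
\end{prop}

\begin{proof}
Assume that $\varphi\neq0$. For a marked point $w$ of $\nu\in\mathcal Z$, denote by $\mu_w$ the multiplicity of $\varphi$ at $\nu(w)$. We first show that
\begin{equation}\label{eq:mult}
\mu_w\geq p-2.
\end{equation}
Suppose that $\mu=\mu_w<p-2$. Take coordinates $x,y$ centered at $\nu(w)$, and let $A,B,C$ be the homogeneous parts of degree $\mu$ of $\varphi_{11},\varphi_{12},\varphi_{22}$. They are not all zero, and the lowest terms of \eqref{eq:closed} give $B^2=AC$ and $B\,\partial_yA=A\,\partial_xC$. There are no quadratic differentials on $\PP^1$, so $\varphi$ pulls back to zero on every branch. It follows that the form
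\[
\Psi=Ax^2+2Bxy+Cy^2
\]
vanishes on $p+1$ distinct lines. Its degree is $\mu+2<p$, so $\Psi=0$. Now $(Ax+By)^2=A\Psi=0$ and $(Bx+Cy)^2=C\Psi=0$, which implies
\[
(A,B,C)=h\cdot(y^2,-xy,x^2)
\]
for a nonzero form $h$ of degree $\mu-2$. By Euler's identity,
\[
0=B\,\partial_yA-A\,\partial_xC=-hxy^2\,(x\,\partial_xh+y\,\partial_yh+4h)=-(\mu+2)\,h^2xy^2.
\]
This is impossible, since $0<\mu+2<p$, and \eqref{eq:mult} follows.

Choose $\nu\in\mathcal Z$ for which the order of vanishing $a\geq0$ of $\varphi$ along the curve $\nu(\PP^1)$ is minimal. The conormal bundle $\mathcal N=\ker(\nu^*\Omega^1_S\to\Omega^1_{\PP^1})$ has degree $3p-1$. \'Etale locally, $\nu$ is the inclusion of a smooth curve $y=0$, and the class of $\varphi$ modulo $y^{a+1}$ defines a nonzero section of the vector bundle $\nu^*\Sym^2\Omega^1_S\otimes\mathcal N^{\otimes a}$. This section vanishes at a marked point $w$ to order at least $\mu_w-a$. The bundle is filtered by line bundles of degree at most $(a+2)(3p-1)$, hence
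\begin{equation}\label{eq:count}
\sum_w(\mu_w-a)\leq(a+2)(3p-1).
\end{equation}
If $a=0$, then \eqref{eq:mult} and \eqref{eq:count} give $(p+1)(p-2)\leq6p-2$, that is, $p\leq7$. If $a\geq1$, then $\varphi$ vanishes to order at least $a$ on each of the $p+1$ branches through $\nu(w)$, so $\mu_w\geq a(p+1)$. Now \eqref{eq:count} gives $a(p-1)^2\leq6p-2$, which again forces $p\leq7$.
\end{proof}

\subsection{Picard surfaces at a ramified prime}\label{subsec:model}

Let $p$ be an odd prime dividing $d$, so that $\delta$ is a uniformizer of $E_p=E\otimes\Q_p$. Let $L$ be an integral lattice of signature $(2,1)$ such that $L\otimes\Z_p$ has Gram matrix $\mathbb H\oplus(1)$, and let $X=SU(L)(N)\backslash\B^2$, with $N\geq3$ prime to $p$. Consider the moduli problem, over the ring of integers of $E_p$, of abelian threefolds $A$ up to prime-to-$p$ isogeny, equipped with:
\begin{itemize}
\item an action $\iota$ of $\cO$, such that $\iota(\delta)$ has characteristic polynomial $(Z-\delta)^2(Z+\delta)$ on $\Lie A$, and $\wedge^2(\iota(\delta)-\delta)=0$ on $\Lie A$;
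\item a polarization, up to $\Z_{(p)}^\times$, whose Rosati involution is the conjugation on $\cO$, and whose kernel has order $p^2$ and is killed by $\iota(\delta)$;
\item a level $N$ structure, modelled on $L$ away from $p$.
\end{itemize}
It is represented by a quasi-projective scheme $\cM^\wedge$, and $X$ is a connected component of its complex fiber \cite[\S1]{PR09}. We denote by $\cM$ the closure of the generic fiber in $\cM^\wedge$, and by $\mathcal A$ the universal abelian scheme.

\begin{thm}[{\cite[\S6]{PR09}, \cite[Prop.\ 4.16]{Arz09}, \cite{Smi11}}]\label{thm:PR}
The scheme $\cM$ is smooth of relative dimension two, and has the same underlying topological space as $\cM^\wedge$.
\end{thm}

We call a point $A\in\cM(k)$ \emph{special} if $\iota(\delta)$ acts as zero on $\Lie A$. The curves in the next proposition lie in the supersingular locus, which was described by Wu \cite{Wu16}. As we need their degrees and tangent lines, we construct them directly, by the method of Moret-Bailly \cite{MB81}.

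\begin{prop}\label{prop:curves}
There is a set of unramified morphisms $\nu\colon\PP^1\to\cM_k$ such that:
\begin{enumerate}
\item $\deg\nu^*\Lie\mathcal A^\vee=2-2p$, and $\nu$ takes $p+1$ points of $\PP^1$ to special points.
\item Through every special point pass $p+1$ branches of these morphisms, with pairwise distinct tangent lines.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A$ be a special point. Denote by $M$ its covariant Dieudonn\'e module over $W=W(k)$, so that $\Lie A=M/VM$. Let $\Pi$ be the action of $\delta$ and $\psi$ the alternating form of the polarization, so that $\Pi^2=-d$ and $\psi(\Pi x,y)=-\psi(x,\Pi y)$. The dual lattice satisfies $M\subset M^\vee\subset\Pi^{-1}M$, and $\dim_kM^\vee/M=2$. Choose $\epsilon\in W^\times$ with $\epsilon^2=p/d$. Then $\Phi=\epsilon\Pi V^{-1}$ is a Frobenius-semilinear isometry of $M[1/p]$ which commutes with $\Pi$. Being special means that $VM=\Pi M$, namely, that $\Phi M=M$.

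The plane $M^\vee/M$ has $p+1$ lines which are stable under $\Phi$. Their preimages $\Lambda$ are self-dual lattices with $F\Lambda=V\Lambda=\Pi\Lambda\subset M$. We attach a curve to each of them. Fix $\Lambda$, and let $B$ be the abelian variety isogenous to $A$ with Dieudonn\'e module $\Lambda$. It inherits the $\cO$-action, the level structure, and a polarization of degree prime to $p$, by which we identify it with $B^\vee$. The kernel of Frobenius on $B$ is isomorphic to $\alpha_p^3$, and is killed by $\delta$.

The space $\Lie B=\Lambda/\Pi\Lambda$ carries the nondegenerate symmetric form $\psi(\Pi x,y)\bmod p$, and $\Phi$ gives it an $\F_p$-structure. Its isotropic lines form a conic $\mathcal C\cong\PP^1$, with $p+1$ rational points. For a line $l$ spanned by the image of $x\in\Lambda$, let $M_l\subset\Lambda$ be the preimage of $l^\perp$. Then
\[
M_l^\vee=\Lambda+W\Pi^{-1}x,
\]
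so $\Pi M_l^\vee\subset M_l$ if and only if $l\in\mathcal C$. Our $M$ is $M_l$ for a rational point $l\in\mathcal C$.

Let $\mathfrak h\subset\Lie B\otimes\cO_{\mathcal C}$ be the tautological line bundle, which has degree $-2$. It is the Lie algebra of a subgroup scheme $\mathcal H\subset\alpha_p^3\times\mathcal C\subset B\times\mathcal C$ of order $p$. Let $\mathcal A_\Lambda$ be the dual of $(B\times\mathcal C)/\mathcal H$, polarized by the composition
\[
\mathcal A_\Lambda\longrightarrow B\times\mathcal C\longrightarrow\mathcal A_\Lambda^\vee.
\]
The Dieudonn\'e module of $B/\mathcal H_l$ is $\Lambda+WV^{-1}x=M_{\Phi l}^\vee$, so the fiber of $\mathcal A_\Lambda$ at $l$ has module $M_{\Phi l}$. Thus the condition on the polarization holds in every fiber. So do the conditions on the Lie algebra, on which $\delta$ acts as a $3\times3$ matrix of square zero. Since $\mathcal C$ is reduced, Theorem \ref{thm:PR} shows that $\mathcal A_\Lambda$ defines a morphism $\nu_\Lambda\colon\mathcal C\to\cM_k$. It takes the rational points of $\mathcal C$ to special points, one of which is $A$. The exact sequence for the quotient by a subgroup of height one,
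\[
0\to\mathfrak h\to\Lie B\otimes\cO_{\mathcal C}\to\Lie\mathcal A_\Lambda^\vee\to\mathfrak h^{\otimes p}\to0,
\]
gives $\deg\Lie\mathcal A_\Lambda^\vee=2-2p$.

Next, take a nonzero tangent vector of $\mathcal C$. If the corresponding first order deformation of $B/\mathcal H_l$ were trivial, then the isogeny from $B$ to it would be constant, by the rigidity of homomorphisms. Its kernel would then be constant too, whereas the line $\mathfrak h$ moves. Hence the deformation and its dual are nontrivial, and $\nu_\Lambda$ is unramified.

It is left to compare the tangent lines at $A$. The Kodaira--Spencer map attaches to a tangent vector at $A$, in a linear manner, a homomorphism $VM/pM\to M/VM$, which vanishes only for the trivial deformation. It is functorial in isogenies, and $\mathcal A_\Lambda$ maps to the constant family $B\times\mathcal C$. Therefore the homomorphism attached to the tangent vector of $\nu_\Lambda$ takes values in
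\[
\ker(\Lie A\to\Lie B)=\Pi\Lambda/\Pi M.
\]
This kernel is a line, so it is exactly the image of the homomorphism. As it determines $\Lambda$, the $p+1$ tangent lines are distinct. We take the set of all $\nu_\Lambda$, for all special points.
\end{proof}

\subsection{Vanishing in characteristic zero}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Let $\varphi\neq0$ be a closed quadratic differential, and assume first that $n=2$. Choose $v\in L$ such that $\langle v,v\rangle$ is negative and prime to $p$. Then $v$ spans an orthogonal summand of $L\otimes\Z_{(p)}$. Up to prime-to-$p$ isogeny, the abelian variety at the point $\C v\in\B^2$ is therefore the product of an elliptic curve and an abelian surface, on whose Lie algebras $\iota(\delta)$ acts by the scalars $-\delta$ and $\delta$. Both factors have complex multiplication, hence potentially good reduction. Thus this point of $X$ reduces to a special point of $\cM_k$.

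Identify $\C$ with an algebraic closure of $W(k)[1/p]$. By the Koecher principle $\varphi$ is algebraic. So $X$, $\varphi$, our point and the isomorphism \eqref{eq:KS} are all defined over a finite extension $K$ of $W(k)[1/p]$ which contains $E_p$. The closure of $X$ in the smooth scheme $\cM\otimes\cO_K$ is one of its connected components. Let $S$ be the connected component of the special fiber which contains our special point. Then $\mathcal X=X\cup S$ is open in $\cM\otimes\cO_K$, and $S$ is a principal prime divisor in it.

The polarization identifies $\Lie\mathcal A$ with $\Lie\mathcal A^\vee$ over $X$. By \eqref{eq:KS}, the line bundle $(\det\Omega^1_{\mathcal X/\cO_K})^{\otimes2}\otimes(\det\Lie\mathcal A^\vee)^{\otimes3}$ is trivial on $X$, and hence on $\mathcal X$. The curves of Proposition \ref{prop:curves} which meet $S$ are contained in it, and so they satisfy $\deg\nu^*\Omega^1_S=\frac32(2p-2)=3(p-1)$. Thus they form a net on $S$.

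After multiplying $\varphi$ by a power of a uniformizer of $K$, it extends to a section of $\Sym^2\Omega^1_{\mathcal X/\cO_K}$ whose restriction to $S$ is nonzero. Local coordinates on $S$ lift to \'etale coordinates on an open subset of $\mathcal X$. In these, \eqref{eq:closed} holds on the generic fiber, and hence also on $S$. This contradicts Proposition \ref{prop:net}.

Now let $n>2$. Denote $L_p=L\otimes\Z_p$, and let $U_0\subset L\otimes\Q_p$ be the three-dimensional $E_p$-subspace spanned by the given summand. Since $U_0$ is nondegenerate, its orbit under $U(L_p)$ is open in the $p$-adic Grassmannian. Choose an open subset of $\B^n$ on which $\varphi$ is the square of a nonzero closed one-form. Consider the complex subspaces of signature $(2,1)$ whose ball meets this subset, and on which this one-form does not restrict to zero. They form a nonempty open set in the complex Grassmannian. By weak approximation, there is an $E$-subspace $U\subset L\otimes\Q$ which lies in both open sets.

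The lattice $L_U=L\cap U$ satisfies the hypothesis of the theorem with $n=2$, and the index $e$ of $L_U\oplus(L\cap U^\perp)$ in $L$ is prime to $p$. Extension by the identity on $U^\perp$ embeds $SU(L_U)(eN)$ in $SU(L)(N)$. Hence $\varphi$ restricts to a nonzero closed quadratic differential on $SU(L_U)(eN)\backslash\B^2$, which we have shown to be impossible.
\end{proof}

\section{Splittings and fixed points}\label{sec:final}

We now deduce the two main theorems.

\begin{thm*}[Theorem \ref{thm:main}]
For even $n\geq2$ and $d\equiv3\pmod8$, $d>3$, the group $SU(n,1;\cO_d)\cong PU(n,1;\cO_d)$ maps onto $\Z/2\Z*\Z/2\Z$.
\end{thm*}

\begin{proof}
Since $\cO_d^\times=\{\pm1\}$ and $n+1$ is odd, we have $U(L_d)=\Gamma_d\times\{\pm I\}$, which gives the isomorphism. Let $f$ and $\chi$ be as in Theorem \ref{thm:form}. Then $f(gt)=\chi(g)f(t)+b(g)$ for constants $b(g)$, and $\rho(g)\colon z\mapsto\chi(g)z+b(g)$ defines an action of $\Gamma_d$ on $\C$. If it had a fixed point $z_0$, then $(f-z_0)^2$ would be a nonconstant $\Gamma_d$-invariant holomorphic function, against the Koecher principle. Hence $\rho(\Gamma_d)$ is infinite. It is finitely generated and $\chi$ is onto, so $\rho(\Gamma_d)\cong\Z^r\rtimes\{\pm1\}$ with $r\geq1$. This group maps onto $\Z\rtimes\{\pm1\}\cong\Z/2\Z*\Z/2\Z$.
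\end{proof}

\begin{thm*}[Theorem \ref{thm:main2}]
If $n\geq2$, a prime $p\geq11$ divides $d$, and $p\nmid N$, then every lattice containing $\Gamma'_d(N)$ has (FA).
\end{thm*}

\begin{proof}
The lattice $L'_d$ satisfies the hypothesis of Theorem \ref{thm:vanishing}, so $\Gamma'_d(3N)\backslash\B^n$ has no nonzero closed quadratic differential. By Proposition \ref{prop:tree}, the group $\Gamma'_d(3N)$ has (FA). It has finite index in any lattice which contains it, so that lattice has (FA) as well.
\end{proof}

\subsection{The remaining cases}

\begin{rem}
For $d=3$, the matrices of determinant one give only a subgroup of index three in $PU(2,1;\cO_3)$. When $n=2$ we did not use Lemma \ref{lem:gaps}, so our proof shows that this subgroup also maps onto $\Z/2\Z*\Z/2\Z$. Thus \cite[Thm.\ 1.1]{Sto07} should be read as a statement about the full projective group and its preimage in $SU(2,1)$. This can be confirmed from the presentation of Falbel and Parker \cite{FP06},
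\[
PU(2,1;\cO_3)=\big\langle P,Q,R\ \big|\ R^2,\ (QP^{-1})^6,\ PQ^{-1}RQP^{-1}R,\ P^3Q^{-2},\ (RP)^3\big\rangle.
\]
Setting $R=1$ gives the $(2,3,6)$ triangle group, whose normal subgroup of index three is $\Z^2\rtimes\{\pm1\}$.
\end{rem}

\begin{rem}
We do not decide whether $\Gamma_d$ has (FA) when $d\not\equiv3\pmod8$ or $n$ is odd, nor whether $\Gamma'_d$ has it for the sixteen divisors $d$ of $210$. The argument of \S\ref{sec:vanishing} does not apply to $\Gamma_d$, because the integral model attached to a self-dual lattice is singular at the special points \cite[\S6]{PR09}. Theorem \ref{thm:main} shows that this is a real obstruction: for every $d\equiv3\pmod8$ other than $3$ and $35$, and every even $n$, the group $\Gamma_d$ splits while its sister does not.
\end{rem}

\end{document}
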